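\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Glimsup}{\mathop{\textrm{$\Gamma\!$--$\varlimsup$}}\nolimits}
\newcommand{\Gliminf}{\mathop{\textrm{$\Gamma\!$--$\varliminf$}}\nolimits}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1.}}

\begin{document}

\title[A barrier proof for the $\Gamma$-entropy cost]
{A barrier proof for the $\Gamma$-entropy cost of scalar conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Bellettini, Bertini, Mariani and
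Novaga on the second order $\Gamma$-limit of the control cost for viscous
scalar conservation laws. The recovery sequence is obtained by trapping the
solution of one forward parabolic equation between two explicit barriers, at
the level of the associated Hamilton--Jacobi equation. The construction needs
neither a splitting of the entropy production nor H\"older continuous
coefficients. It applies to every solution of finite cost, and therefore gives
the full $\Gamma$-convergence.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:1}

Consider the scalar conservation law
\begin{equation}
\label{e:cl}
u_t+f(u)_x=0
\end{equation}
where $(t,x)\in[0,T]\times\R$, the density $u$ takes values in $[0,1]$, and
the flux $f$ is Lipschitz. Among the weak solutions to \eqref{e:cl}, vanishing
viscosity selects the entropic ones. To approach the others, the viscous
equation has to be driven by a \emph{control} $e=e(t,x)$,
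\begin{equation}
\label{e:control}
u_t+f(u)_x=\frac\eps2\big(D(u)u_x\big)_x-\big(\sqrt{\sigma(u)}\,e\big)_x .
\end{equation}
Here $D$ is the diffusion coefficient and $\sigma$ the conductivity. The
\emph{cost} $I_\eps(u)$ is the least value of $\frac12\int dt\,dx\,e^2$ among
the controls which produce $u$. Its asymptotic behavior as $\eps\to0$ is the
variational counterpart of the large deviations problem for the asymmetric
exclusion process studied by Jensen and Varadhan \cite{Je,Va}.

The functionals $H_\eps:=\eps^{-1}I_\eps$ were analyzed by Bellettini, Bertini,
Mariani and Novaga \cite{BBMN}. Their candidate $\Gamma$-limit is the
\emph{entropy cost} $H$, the positive part of the entropy production weighted
by $D/\sigma$. In \cite[Theorem~2.5]{BBMN} they establish the $\Gamma$-liminf
inequality, the equicoercivity, and a $\Gamma$-limsup inequality with $H$
replaced by its relaxation $\overline H$ from a class of
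\emph{entropy-splittable} solutions. For these solutions the positive and the
negative entropy production have separated supports, except at a nowhere dense
set of times. The $\Gamma$-limsup inequality with $H$ itself is left open
there. (The first order $\Gamma$-limit on Young measures, also found in
\cite{BBMN}, is a separate statement, which we neither use nor discuss.)

Most of the work in \cite[Theorem~2.5]{BBMN} lies in the upper bound. The strip
is cut into countably many rectangles, forward and backward parabolic problems
are solved on them, and a family of controlled solutions depending on four
parameters is assembled. Its limit is then identified by means of Kruzkov's
theorem, the trace theorem of Chen and Rascle \cite{CR}, and an $L_1$ stability
estimate which requires $D$ and $\sigma$ to be H\"older continuous with exponent
larger than $1/2$.

In this paper we replace that construction by a comparison argument. We pass to
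the potential $b$, with $b_x=u$ and $b_t=-f(u)$, and write down an upper barrier
close to $b$: it is an inf-convolution of $b$, with finitely many parabolic arcs
replaced by travelling waves. A lower barrier follows by reflection. The
solution of a single forward equation stays between the two, so that no limit
has to be identified. The only information needed on $u$ comes from one
integration by parts. Since splittability plays no role, the shorter proof also
gives a stronger result: $H_\eps$ $\Gamma$-converges to $H$ on the whole space.

Our proofs of the lower bound and of the equicoercivity are streamlined versions
of those in \cite{BBMN}, and the optimal transition layer is the time reversed
viscous shock already used there. Subdifferentials, barriers and
inf-convolutions are standard tools for viscosity solutions \cite{CL,LL}. The
principle that a violation of the viscosity inequalities forces a definite
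amount of entropy production goes back to Ambrosio, Lecumberry and Rivi\`ere
\cite{ALR} and, for convex fluxes, to De Lellis, Otto and Westdickenberg
\cite{DOW}; Lemma~\ref{l:dip} is a quantitative version of it for arbitrary
fluxes. An upper bound for related functionals in a $BV$ setting is due to
Poliakovsky \cite{Po}. Concentration of the entropy production on Lipschitz
curves has been proved through Lagrangian representations by Marconi \cite{Ma}
and by Ancona, Marconi and Talamini \cite{AMT}; we do not use these results. On
the probabilistic side, Quastel and Tsai \cite{QT} obtain the large deviations
of the totally asymmetric exclusion process from exact formulas, with a relaxed
rate functional, and costs carried by countably many paths appear in the work of
Das, Dauvergne and Vir\'ag \cite{DDV} on the directed landscape.

\section{Notation and results}
\label{s:2}

Throughout, $f$ is Lipschitz on $[0,1]$, and $V>0$ is a Lipschitz constant for
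it. The functions $D$ and $\sigma$ are continuous on $[0,1]$, with $D>0$ on
$[0,1]$ and $\sigma>0$ on $(0,1)$. We set $\Omega:=(0,T)\times\R$ and
$a^\pm:=\max\{\pm a,0\}$. Integrals without a specified domain are over
$\Omega$. Unless otherwise stated, $C$ depends only on $T$, $f$, $D$, $\sigma$.

\medskip
\noindent\textit{Spaces and cost functionals}

The setting is that of \cite{BBMN}. Let $U$ be the set of measurable maps
$\R\to[0,1]$, with the distance
\[
d_U(u,u'):=\sum_{N\ge1}2^{-N}\frac{\|u-u'\|_{-1,N}}{1+\|u-u'\|_{-1,N}}
\]
where $\|\cdot\|_{-1,N}$ is the norm dual to $\|\varphi_x\|_{L_2}$,
$\varphi\in C_{\rm c}^\infty((-N,N))$. The space $U$ is compact. Let
$\mc U:=C([0,T];U)$, with the uniform distance $d_{\mc U}$. We denote by $\mc X$
the same set, metrized so that convergence means convergence both in $\mc U$ and
in $L_{1,\rm loc}([0,T]\times\R)$.

For $\eps\in(0,1]$ and $u\in\mc X$ with $u_x\in L_{2,\rm loc}([0,T]\times\R)$, set
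\begin{equation}
\label{e:I}
I_\eps(u):=\sup_{\varphi\in C_{\rm c}^\infty(\Omega)}\int\! dt\,dx\,
\Big[-u\varphi_t-f(u)\varphi_x+\frac\eps2D(u)u_x\varphi_x
-\frac12\sigma(u)\varphi_x^2\Big]
\end{equation}
and set $I_\eps(u):=+\infty$ for the other $u\in\mc X$. Finally,
$H_\eps:=\eps^{-1}I_\eps$.

\medskip
\noindent\textit{Entropy cost}

Given a weak solution $u\in\mc X$ to \eqref{e:cl} and $v\in[0,1]$, consider the
distribution on $\Omega$
\begin{equation}
\label{e:rho}
\varrho_u(v):=\frac12\Big\{|u-v|_t+\big[\sgn(u-v)\,(f(u)-f(v))\big]_x\Big\}.
\end{equation}
For each test function $\varphi$, the map $v\mapsto\varrho_u(v)(\varphi)$ is
continuous. If $\eta\in C^2([0,1])$ and $q'=\eta'f'$, then $\eta$ differs from
$\frac12\int_0^1dv\,\eta''(v)|\cdot-v|$ by an affine function, whence
\begin{equation}
\label{e:kin}
\eta(u)_t+q(u)_x=\int_0^1\!dv\,\eta''(v)\,\varrho_u(v).
\end{equation}
Let $\|\varrho_u^+(v)\|:=\sup\{\varrho_u(v)(\varphi):\varphi\in
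C^\infty_{\rm c}(\Omega),\ 0\le\varphi\le1\}$. When this number is finite,
$\varrho_u(v)$ is a Radon measure and $\|\varrho_u^+(v)\|$ is the mass of its
positive part $\varrho_u^+(v;\cdot)$. Define
\begin{equation}
\label{e:H}
H(u):=\int_0^1\!dv\,\frac{D(v)}{\sigma(v)}\,\|\varrho_u^+(v)\|
\end{equation}
if $u$ is a weak solution, and $H(u):=+\infty$ otherwise.

This is the functional of \cite{BBMN}. There, $H$ is given by \eqref{e:H} on
\emph{entropy-measure solutions}, with $\varrho_u$ defined through
\eqref{e:kin}, and is $+\infty$ elsewhere. Now \eqref{e:kin} determines
$\varrho_u(v)$ for a.e.\ $v$. Moreover, if \eqref{e:H} is finite, then the
positive part of \eqref{e:kin} has finite mass for every convex $\eta$, so that
$u$ is an entropy-measure solution by definition.

\medskip
\noindent\textit{$\Gamma$-convergence}

As usual, $(\Gliminf H_\eps)(u)$ and $(\Glimsup H_\eps)(u)$ are the infima of
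$\varliminf_\eps H_\eps(u^\eps)$ and $\varlimsup_\eps H_\eps(u^\eps)$ over
$u^\eps\to u$ in $\mc X$. The family $\{H_\eps\}$ is \emph{equicoercive} if
$\bigcup_{\eps\in(0,1]}\{H_\eps\le M\}$ is precompact for each $M>0$.

\begin{theorem}
\label{t:main}
The following statements hold on $\mc X$.
\begin{itemize}
\item[(i)] $\Gliminf H_\eps\ge H$.
\item[(ii)] If $f$ is affine on no interval, $\{H_\eps\}$ is equicoercive.
\item[(iii)] If $f$ is affine on no interval, $\Glimsup H_\eps\le H$.
\end{itemize}
\end{theorem}

Items (i) and (ii) are those of \cite[Theorem~2.5]{BBMN}. Item (iii) of that
theorem assumes in addition $f\in C^2$ and $D,\sigma\in C^\alpha$ with
$\alpha>1/2$, and states that $\Glimsup H_\eps\le\overline H$, where
\[
\overline H(u):=\inf\big\{\varliminf\nolimits_n H(u_n)\,:\,
u_n\in\mc S_\sigma,\ u_n\to u\text{ in }\mc X\big\}
\]
for a certain class $\mc S_\sigma$ of entropy-splittable solutions. This follows
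from Theorem~\ref{t:main} whatever the class is: being a $\Gamma$-limit, $H$ is
lower semicontinuous, and so $H\le\overline H$.

\medskip
\noindent\textit{Outline of the proofs}

Items (i) and (ii) follow from the entropy balance for \eqref{e:control}, and are
proved in Section~\ref{s:3}. To explain (iii), take a shock from $u_-$ to
$u_+>u_-$, let $\ell$ be the chord of $f$ over $[u_-,u_+]$, and suppose that
$\ell>f$ in between. The travelling wave with
$\frac\eps2D(u)u_x=(\ell-f)(u)$ solves \eqref{e:control} with
$e=2(\ell-f)(u)/\sqrt{\sigma(u)}$. Its rescaled cost per unit time is
$\int_{u_-}^{u_+}dv\,(\ell-f)D/\sigma$, as prescribed by $H$.

For the potential $b$, such a shock is a convex corner at which the viscosity
supersolution inequality fails. In Section~\ref{s:4} we show that, if
$H(u)<+\infty$, then at almost every time this inequality fails by more than
$\kappa$ at finitely many points only. In Section~\ref{s:5} we insert travelling
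waves at these points. All the remaining errors are bounded, uniformly in $x$, by
a function $k(t)$ with integral $O(\kappa)$. They need no control at all, since
they only move the barrier by $\int_0^tk$.

\section{A priori bounds, lower bound and equicoercivity}
\label{s:3}

\begin{lemma}
\label{l:apriori}
Let $u\in\mc X$ with $u_x\in L_{2,\rm loc}([0,T]\times\R)$. Then $H_\eps(u)$ is
the minimum of $\frac1{2\eps}\int dt\,dx\,e^2$ over the $e\in L_2(\Omega)$ for
which \eqref{e:control} holds, with $\min\emptyset=+\infty$. Suppose it is
finite, let $e$ be optimal, and set $j:=\frac\eps2D(u)u_x-\sqrt{\sigma(u)}\,e$.
Then for $\eta\in C^2([0,1])$ and $q'=\eta'f'$
\begin{equation}
\label{e:chain}
\eta(u)_t+q(u)_x=\big(\eta'(u)j\big)_x-\eta''(u)\,u_x\,j
\end{equation}
and for $L>0$
\begin{equation}
\label{e:energy}
\int_{[0,T]\times[-L,L]}\!dt\,dx\,\big(\eps u_x^2+\eps^{-1}j^2\big)
\le C\big(1+L+H_\eps(u)\big),
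\end{equation}
where $C$ depends only on $T$, $V$, $\min D$, $\max D$ and $\max\sigma$.
\end{lemma}

\begin{proof}
By homogeneity, the part of \eqref{e:I} which is linear in $\varphi$ is bounded by
$\sqrt{2I_\eps(u)}\,\|\sqrt{\sigma(u)}\,\varphi_x\|_{L_2}$. If $I_\eps(u)<+\infty$,
the Riesz theorem represents it as $\int dt\,dx\,\sqrt{\sigma(u)}\,e\,\varphi_x$ with
$\|e\|^2_{L_2}\le2I_\eps(u)$, and this is \eqref{e:control}. Conversely,
\eqref{e:control} implies $2I_\eps(u)\le\|e\|_{L_2}^2$ by completing the square.

We have $u_t+f(u)_x=j_x$, with $u_x$, $f(u)_x$ and $j$ in $L_{2,\rm loc}$.
Mollifying this equation, multiplying by $\eta'$ of the mollified $u$, and passing
to the limit gives \eqref{e:chain}.

Let $\phi(x)\in[0,1]$ be a cutoff equal to $1$ on $[-L,L]$, supported in
$[-L-1,L+1]$, with $|\phi'|\le2$. Testing \eqref{e:chain} for $\eta(v)=v^2/2$
against $\phi^2$ times an approximation of $\one_{(0,T)}(t)$, we get
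\[
\int\!dt\,dx\,u_xj\,\phi^2\le C(1+L)+2\int\!dt\,dx\,|j|\,\phi\,|\phi'|.
\]
Since $u_xj\ge\frac\eps4(\min D)u_x^2-C\eps^{-1}e^2$ and
$|j|\le C(\eps|u_x|+|e|)$, Young's inequality yields \eqref{e:energy}.
\end{proof}

\noindent
\textbf{Proof of Theorem~\ref{t:main}, item (i): $\Gamma$-liminf inequality.}
Let $u^\eps\to u$ in $\mc X$. Passing to a subsequence, assume
$H_\eps(u^\eps)\to M<+\infty$, and let $e^\eps$, $j^\eps$ be as in
Lemma~\ref{l:apriori}. By \eqref{e:energy}, $j^\eps\to0$ in $L_{2,\rm loc}$, so
that $u$ is a weak solution. The inequality $(a-c)^2\ge-4ac$, with
$a=\frac\eps2D(u^\eps)u^\eps_x$ and $c=j^\eps$, gives
\begin{equation}
\label{e:square}
-\frac{D(u^\eps)}{\sigma(u^\eps)}\,u^\eps_x\,j^\eps\le\frac{(e^\eps)^2}{2\eps}
\qquad\text{on }\{0<u^\eps<1\}.
\end{equation}
Let $\alpha^\eps$ be the image of the measure $(2\eps)^{-1}(e^\eps)^2dt\,dx$ under
$u^\eps$. Along a subsequence, $\alpha^\eps$ converges weakly to a measure
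$\alpha$ on $[0,1]$ of mass $M$.

Take $0\le\omega\in C_{\rm c}((0,1))$ and $\varphi\in C^\infty_{\rm c}(\Omega)$
with $0\le\varphi\le1$. Test \eqref{e:chain}, for $u^\eps$ and
$\eta''=\omega D/\sigma$, against $\varphi$. Using \eqref{e:square} and
\eqref{e:kin} we obtain in the limit
\[
\int_0^1\!dv\,\omega(v)\frac{D(v)}{\sigma(v)}\,\varrho_u(v)(\varphi)
\le\int_{[0,1]}\!\alpha(dv)\,\omega(v).
\]
Hence $D(v)\sigma(v)^{-1}\varrho_u(v)(\varphi)\le\frac{d\alpha}{dv}(v)$ at each
$v\in(0,1)$ where this derivative exists. Optimizing over $\varphi$ and
integrating in $v$ we get $H(u)\le M$.
\qed

\medskip
We use two classical facts from compensated compactness, see \cite{Ta} and
\cite[Ch.~9]{Se}. \emph{Murat's lemma} states that a bounded sequence in
$W^{-1,\infty}(\Omega)$, which is the sum of a precompact sequence in
$H^{-1}_{\rm loc}$ and a bounded sequence in $L_{1,\rm loc}$, is precompact in
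$H^{-1}_{\rm loc}$. The \emph{div--curl lemma} states that if two sequences of
vector fields on $\Omega$ converge weakly* in $L_\infty$, and their divergences
are precompact in $H^{-1}_{\rm loc}$, then their determinant converges weakly* to
the determinant of the limits.

\medskip
\noindent
\textbf{Proof of Theorem~\ref{t:main}, item (ii): equicoercivity.}
Let $H_{\eps_n}(u^n)\le M$. By \eqref{e:energy} the fluxes $f(u^n)-j^n$ are
bounded in $L_{2,\rm loc}$, so that
$\|u^n(t)-u^n(s)\|_{-1,N}\le C_{M,N}|t-s|^{1/2}$. By the Ascoli--Arzel\`a theorem
a subsequence converges in $\mc U$. If $\inf_n\eps_n>0$, then $u^n_x$ is bounded
in $L_{2,\rm loc}$, and the convergence is strong by interpolation.

We can thus assume $\eps_n\to0$, and that $u^n$ generates a Young measure
$\mu_{t,x}$. By \eqref{e:energy}, $j^n\to0$ in $L_{2,\rm loc}$ and $u^n_xj^n$ is
bounded in $L_{1,\rm loc}$. By \eqref{e:chain} and Murat's lemma, the div--curl
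lemma applies to $(u^n,f(u^n))$ and $(\eta(u^n),q(u^n))$. It gives, for a.e.\
$(t,x)$,
\[
\iint\mu_{t,x}(dv)\,\mu_{t,x}(dw)
\Big[(w-v)\int_v^w\eta'f'-\int_v^w\eta'\int_v^wf'\Big]=0 .
\]
Letting $\eta'\to f'$ boundedly and a.e.\ along a sequence, the same identity holds
with $\eta'=f'$. By the Cauchy--Schwarz inequality the bracket is then positive
for $v\ne w$, because $f$ is affine on no interval. Therefore $\mu_{t,x}$ is a
Dirac mass, and $u^n$ converges in $L_{1,\rm loc}$.
\qed

\section{Corners of solutions with finite cost}
\label{s:4}

In this section and the next, $u\in\mc X$ is fixed and $H(u)<+\infty$. Since
$D/\sigma$ is bounded below, $\nu:=\int_0^1dv\,\varrho_u^+(v;\cdot)$ is a finite
measure on $\Omega$. Let $b$ be a Lipschitz function on $[0,T]\times\R$ with
$b_x=u$ and $b_t=-f(u)$. By continuity, $b(t)_x=u(t)$ for every $t$.

For $0<h<t<T$, $y\in\R$ and $r>0$, consider the trapezoid
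\[
Z(t,y,r,h):=\big\{(s,x):\ t-h<s<t,\ |x-y|<r+V(t-s)\big\}.
\]
Its \emph{base} is the closed side at time $t-h$. The next lemma says that $b$
cannot sink below an affine solution without producing entropy.

\begin{lemma}
\label{l:dip}
Let $v\in[0,1]$ with $\|\varrho_u^+(v)\|<+\infty$, let $c\in\R$, and set
$w(s,x):=b(s,x)-vx+f(v)s-c$. If $w\ge0$ on the base of $Z=Z(t,y,r,h)$, then
\begin{align}
\label{e:dip1}
\int_{y-r}^{y+r}\!dx\,\big|(w^-)_x(t,x)\big|&\le2\,\varrho_u^+(v;Z),\\
\label{e:dip2}
\int_{y-r}^{y+r}\!dx\,w^-(t,x)&\le2Vh\,\varrho_u^+(v;Z).
\end{align}
\end{lemma}

\begin{proof}
We have $w_x=u-v$ and $w_s=f(v)-f(u)$. Hence $|w_s|\le V|w_x|$ and
$2\varrho_u(v)=|w_x|_s-(w_s\sgn w_x)_x$. As $\varrho_u(v)$ is a measure, this
identity can be tested against compactly supported Lipschitz functions.

Let $G:\R\to[0,1]$ be smooth and vanish in a neighborhood of $[0,+\infty)$. Let
$\zeta(s)\in[0,1]$ be Lipschitz and nonincreasing, and vanish for $s$ near $t$ and
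beyond. Set $\xi(s,x):=\min\{1,N(r+V(t-s)-|x-y|)^+\}$. The function
$G(w)\zeta\xi$ vanishes near the base, so that its product with $\one_{\{s>t-h\}}$
is an admissible test function, lying between $0$ and $\one_Z$. The two terms
containing $G'$ cancel. Since $\xi_s=-V|\xi_x|$, we get
\begin{align*}
2\varrho_u^+(v;Z)&\ge-\int_Z\!ds\,dx\,G(w)
\big[|w_x|\,(\zeta\xi)_s-w_s\sgn(w_x)\,\zeta\xi_x\big]\\
&\ge-\int_Z\!ds\,dx\,G(w)\,|w_x|\,\zeta'\xi .
\end{align*}
Let $N\to\infty$ and $G\uparrow\one_{(-\infty,0)}$. As $\zeta$ is arbitrary,
\eqref{e:dip1} holds with $t$ replaced by a.e.\ $s\in(t-h,t)$. It then holds at
$t$, by lower semicontinuity of the total variation. Finally, \eqref{e:dip2}
follows by integrating $|(w^-)_s|\le V|(w^-)_x|$ over $(t-h,t)\times(y-r,y+r)$.
\end{proof}

For $(t,y)\in\Omega$, the \emph{subdifferential} $\partial^-b(t,y)$ is the closed
set of the pairs $(p,v)$ such that
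\[
b(s,x)\ge b(t,y)+p(s-t)+v(x-y)-o\big(|s-t|+|x-y|\big).
\]
For such a pair, $u_-\le v\le u_+$, where
\[
u_-:=\varlimsup_{z\uparrow0}\frac{b(t,y+z)-b(t,y)}z,\qquad
u_+:=\varliminf_{z\downarrow0}\frac{b(t,y+z)-b(t,y)}z
\]
belong to $[0,1]$. We call $y$ a \emph{convex corner} at time $t$ if $u_-<u_+$. We
call $y$ \emph{$\kappa$-defective} at time $t$ if $p+f(v)<-\kappa$ for some
$(p,v)\in\partial^-b(t,y)$.

We will also use the \emph{reflected} solution $\tilde u(t,x):=u(t,-x)$. It solves
\eqref{e:cl} with flux $-f$, its potential is $\tilde b(t,x):=-b(t,-x)$, and
$\varrho_{\tilde u}(v)$ is the mirror image of $\varrho_u(v)$. The mirror images of
the convex corners of $\tilde b$ are the \emph{concave corners} of $b$. No point
is a corner of both kinds.

\begin{proposition}
\label{p:corner}
There is a countable family $\mc G$ of Lipschitz maps $[0,T]\to\R$ such that the
following holds for a.e.\ $t$.
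\begin{itemize}
\item[(i)] Each convex corner $y$ equals $\gamma(t)$ for some $\gamma\in\mc G$.
For any such $\gamma$,
\[
\partial^-b(t,y)=\big\{(-\ell_{t,y}(v),v):v\in[u_-,u_+]\big\},\quad
\ell_{t,y}(v):=v\dot\gamma(t)-\tfrac d{dt}b(t,\gamma(t)).
\]
\item[(ii)] For each $\kappa>0$ there are finitely many $\kappa$-defective points.
\item[(iii)] At each convex corner, $\rho_{t,y}:=\ell_{t,y}-f$ satisfies
$\rho_{t,y}(u_\pm)\le0$.
\end{itemize}
Moreover, set
\[
H^\cup:=\int_0^T\!dt\sum_{y\text{ \rm convex corner}}\int_{u_-}^{u_+}\!dv\,
\rho_{t,y}^+(v)\frac{D(v)}{\sigma(v)}
\]
and let $H^\cap$ be the same quantity for the reflected solution. Then
\begin{equation}
\label{e:sum}
H^\cup+H^\cap\le H(u).
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1.} We prove (i). For rational $v$ and a compact interval $I$ with
rational endpoints, the function $m_{I,v}(t):=\min_{x\in I}[b(t,x)-vx]$ is
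Lipschitz. Let $\mc G$ consist of the maps $(m_{I,v}-m_{I,v'})/(v'-v)$, $v<v'$.
Take $t$ at which all the $m_{I,v}$, and all the maps $b(\cdot,\gamma(\cdot))$ with
$\gamma\in\mc G$, are differentiable.

Let $y$ be a convex corner and $v\in(u_-,u_+)$ be rational. For every small $I$
with $y$ in its interior, the minimum $m_{I,v}(t)$ is attained at $y$. Using two
values of $v$, we find $y=\gamma(t)$ with $\gamma\in\mc G$. Since
$b(s,x)\ge m_{I,v}(s)+vx$ near $(t,y)$, with equality at $(t,y)$, we also have
$(\dot m_{I,v}(t),v)\in\partial^-b(t,y)$. On the other hand, restricting the
subdifferential inequality to the graph of $\gamma$ shows that each
$(p,v)\in\partial^-b(t,y)$ satisfies $p=-\ell_{t,y}(v)$. As $\partial^-b(t,y)$ is
closed, (i) follows.

\step2 Let $\kappa\in(0,1]$ and $(p,v)\in\partial^-b(t,y)$ with
$p+f(v)\le-\kappa$. The function
$w(s,x):=b(s,x)-b(t,y)-v(x-y)+f(v)(s-t)$ satisfies
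\begin{equation}
\label{e:w}
w(s,x)\ge-\big(p+f(v)\big)(t-s)-o\big(|s-t|+|x-y|\big).
\end{equation}
We claim that there is $c_\kappa>0$, depending only on $\kappa$ and $V$, such that
for each $M\in\R$ and all small $h$
\begin{equation}
\label{e:dens}
w(t,y+Mh)\le\kappa h/4\quad\Longrightarrow\quad
\nu\big(Z(t,y+Mh,h,h)\big)\ge c_\kappa h .
\end{equation}
Write $y':=y+Mh$ and $Z:=Z(t,y',h,h)$. By \eqref{e:w}, $w\ge3\kappa h/4$ on the base
of $Z$. For $v'\in[0,1]$ with $|v'-v|\le\delta:=\kappa/(4+8V)$, the function
\[
w':=w-(v'-v)(x-y')+\big(f(v')-f(v)\big)(s-t)-\kappa h/2
\]
is then nonnegative on the base, while $w'(t,y')\le-\kappa h/4$. As $w'$ is
$1$-Lipschitz in $x$, \eqref{e:dip2} gives
$(\kappa h/4)^2\le2Vh\,\varrho_u^+(v';Z)$ for a.e.\ such $v'$. Integration in $v'$
proves the claim, with $c_\kappa=\delta\kappa^2/(32V)$.

\step3 We prove (ii) and (iii). Suppose that there are $n$ distinct
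$\kappa$-defective points at time $t$, with $\kappa\le1$. Apply \eqref{e:dens} with
$M=0$ at each of them. For small $h$ the trapezoids are disjoint, so that
$\nu((t-h,t)\times\R)\ge nc_\kappa h$. Thus (ii) holds whenever the monotone function
$t\mapsto\nu((0,t]\times\R)$ has a finite derivative.

For $\gamma\in\mc G$ let
$F_n(t):=\nu\{(s,x):s\le t,\ 0<|x-\gamma(s)|<1/n\}$. Since
$\int_0^TF_n'\le F_n(T)\to0$, we have $\inf_nF_n'(t)=0$ for a.e.\ $t$. Take such a
$t$, at which also (i) holds, and let $y=\gamma(t)$ be a convex corner. Suppose that
$\rho_{t,y}(v)>0$ for some $v\in[u_-,u_+]$. By (i), Step~2 applies with
$\kappa=\min\{1,\rho_{t,y}(v)\}$. For $M=\pm(2+V+\Lip\gamma)$ the trapezoid in
\eqref{e:dens} does not meet the graph of $\gamma$, and so its $\nu$-measure is
$o(h)$. Therefore $w(t,y+Mh)>\kappa h/4$ for both signs of $M$ and all small $h$.
This implies $u_-<v<u_+$, which proves (iii).

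\step4 We prove \eqref{e:sum}. Fix $v$ with $\|\varrho_u^+(v)\|<+\infty$. Let $t$ be
as in (i), and let $y$ be a convex corner with $u_-<v<u_+$ and
$0<a<\rho_{t,y}(v)$. Define $w$ as in Step~2. There is $c>0$ such that
$w(t,y+z)\ge c|z|$ for small $z$. Let $Z:=Z(t,y,ah/c,h)$ with $h$ small. The function
$w-ah$ is nonnegative on the base of $Z$, by \eqref{e:w}. It is also nonnegative at
$(t,y\pm ah/c)$, and it equals $-ah$ at $(t,y)$. Hence \eqref{e:dip1} gives
$\varrho_u^+(v;Z)\ge ah$.

By reflection, the same bound holds at concave corners. Trapezoids around finitely
many distinct corners are disjoint for small $h$. Thus, for a.e.\ $t$, the sum of
$\rho^+_{t,y}(v)\one_{(u_-,u_+)}(v)$ over the convex corners of $b$ and of $\tilde b$
is at most $\frac d{dt}\varrho_u^+(v;(0,t]\times\R)$. This sum is measurable in
$(t,v)$ by (i). Integrating against $D(v)\sigma(v)^{-1}dt\,dv$ we get \eqref{e:sum}.
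\end{proof}

\section{$\Gamma$-limsup inequality}
\label{s:5}

A function $\psi(t,x)$ is \emph{semiconcave} if $\psi(t,x)-Ax^2$ is concave in $x$
for some constant $A$. In this case $\psi_{xx}$ denotes the a.e.\ derivative of
$\psi_x$. We set
\[
R[\psi]:=\frac\eps2D(\psi_x)\psi_{xx}-\psi_t-f(\psi_x).
\]

\begin{proposition}
\label{p:barrier}
For each $\kappa\in(0,1)$ there is a compact set $J\subset(0,1)$ with the following
property. For all small $\eps$ there exist a semiconcave Lipschitz function $\psi$ on
$[0,T]\times\R$, with $0\le\psi_x\le1$ and $|\psi-b|\le\kappa$, and bounded measurable
functions $k(t)\ge0$ and $e(t,x)\ge0$, the latter compactly supported, such that
\begin{gather}
\label{e:super}
R[\psi]\le\one_J(\psi_x)\sqrt{\sigma(\psi_x)}\,e+k\quad\text{a.e.},\\
\label{e:cost}
\int_0^T\!dt\,k\le C\kappa,\qquad\frac1{2\eps}\int\!dt\,dx\,e^2\le H^\cup .
\end{gather}
\end{proposition}

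\begin{proof}
\textit{Step 1.} We select finitely many corners. A \emph{patch}
$(\gamma,v^-,v^+,\ell)$ consists of a curve $\gamma\in\mc G$, two rationals
$0<v^-<v^+<1$, and an affine function $\ell$ with rational coefficients. It
\emph{fits} the convex corner $y$ at time $t$ if $\gamma(t)=y$,
$u_-<v^-<v^+<u_+$, and
\begin{equation}
\label{e:fit}
\rho_{t,y}\le\kappa\ \text{ on }[u_-,v^-]\cup[v^+,u_+],\qquad
\ell\le\ell_{t,y}\le\ell+\kappa\ \text{ on }[0,1].
\end{equation}
By Proposition~\ref{p:corner} (i) and (iii), for a.e.\ $t$ each convex corner is
fitted by some patch. Enumerate the patches, and let $A_i$ be the measurable set of
times at which $\gamma_i(t)$ is a convex corner and the $i$-th patch is the first one
to fit it. By Proposition~\ref{p:corner} (ii), there are an integer $n$ and a set $B$
of times, with $|B|\le\kappa$, such that for $t\notin B$ each $\kappa$-defective convex
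corner equals $\gamma_i(t)$ for some $i\le n$ with $t\in A_i$. From now on $i\le n$.
Set
\begin{gather*}
J:=\bigcup\nolimits_i[v_i^-,v_i^+],\qquad g_i:=\kappa+(\ell_i-f)^+,\\
\Lambda:=2\max|f|+\max_i\big[\max g_i+\Lip\gamma_i+\Lip b(\cdot,\gamma_i(\cdot))\big].
\end{gather*}
Approximating the $A_i$ by finite unions of intervals, choose Lipschitz functions
$\theta_i:[0,T]\to[0,1]$ such that $\theta_i=\one_{A_i}$ outside a set $B'$ with
$\Lambda|B'|\le\kappa$. None of these objects depends on $\eps$.

\step2 We define $\psi$. Let $\lambda:=\sqrt\eps$, $P(z):=z^2/(2\lambda)$, and
\[
\psi_0(t,x):=\min_{y\in\R}\big[b(t,y)+P(x-y)\big].
\]
This function is Lipschitz and semiconcave, with $0\le(\psi_0)_x\le1$,
$|(\psi_0)_t|\le\max|f|$, $(\psi_0)_{xx}\le1/\lambda$ and $b-\lambda\le\psi_0\le b$.

On $(\lambda v_i^-,\lambda v_i^+)$, replace $P$ by the maximum of its tangent lines at
the two endpoints, and round off the resulting angle by a convex arc solving
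\begin{equation}
\label{e:profile}
\frac\eps2D(P_i')\,P_i''=g_i(P_i').
\end{equation}
Call $P_i$ the function so obtained, and call \emph{core} the interval occupied by the
arc. Along the arc the slope increases from $v_i^-$ to $v_i^+$, so the core has length
$\eps\int_{v_i^-}^{v_i^+}D/(2g_i)=O(\eps)$, and a suitable translate of the arc is
tangent to both lines at its endpoints. At the angle, $P$ exceeds the lines by
$\lambda(v_i^+-v_i^-)^2/8$. As $\eps\ll\lambda$, for small $\eps$ we thus have
$P_i\in C^{1,1}(\R)$ and
\[
P-\lambda\le P_i<P\ \text{ on }(\lambda v_i^-,\lambda v_i^+),\qquad
P_i=P\ \text{ elsewhere}.
\]
Define
\begin{gather*}
\psi_i(t,x):=b(t,\gamma_i(t))+P_i\big(x-\gamma_i(t)\big)+\lambda\big(1-\theta_i(t)\big),\\
\psi:=\min\{\psi_0,\psi_1,\dots,\psi_n\}.
\end{gather*}
Since $\psi_0\le b(t,\gamma_i(t))+P(x-\gamma_i(t))$, we have $\psi_i\ge\psi_0-\lambda$,
and $\psi_i<\psi_0$ is possible only if $\theta_i(t)>0$ and
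$x-\gamma_i(t)\in(\lambda v_i^-,\lambda v_i^+)$. Hence $\psi$ is Lipschitz and
semiconcave, $0\le\psi_x\le1$, and $|\psi-b|\le2\lambda$. On each set
$\{\psi=\psi_i\}$, $0\le i\le n$, the derivatives $\psi_t,\psi_x,\psi_{xx}$ agree a.e.\
with those of $\psi_i$. We take $\eps$ so small that
$\lambda(2+\max D+\max_i\Lip\theta_i)\le\kappa$.

\step3 We estimate $R[\psi]$ on $\{\psi=\psi_0\}$. There
$\frac\eps2D(\psi_x)\psi_{xx}\le\kappa$, so that $R[\psi]\le\kappa+2\max|f|$. We claim
that $R[\psi]\le2\kappa$ a.e.\ on this set when $t\notin B\cup B'$.

Let $\psi_0$ be differentiable at $(t,x)$, with gradient $(p,v)$, and let $y$ be a
minimizer in its definition. Then $x=y+\lambda v$. Also
$(p,v)\in\partial^-b(t,y)$, because $b(s,y+z)\ge\psi_0(s,x+z)-P(x-y)$ with equality at
$(s,z)=(t,0)$. Suppose that $p+f(v)<-\kappa$, so that $y$ is $\kappa$-defective. If $y$
is not a convex corner, then $v=u_-=u_+$ is determined by $y$. By
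Proposition~\ref{p:corner} (ii), this case concerns only finitely many $x$ for a.e.\
$t$. If $y$ is a convex corner and $t\notin B\cup B'$, then $y=\gamma_i(t)$ with
$t\in A_i$ and $\theta_i(t)=1$. As $\rho_{t,y}(v)>\kappa$, \eqref{e:fit} forces
$v\in(v_i^-,v_i^+)$. But then $\psi_i(t,x)<b(t,y)+P(x-y)=\psi_0(t,x)$, so that
$\psi\ne\psi_0$ at $(t,x)$. The claim follows.

\step4 We estimate $R[\psi]$ on $\{\psi=\psi_i<\psi_0\}$. There
$v:=\psi_x\in[v_i^-,v_i^+]$ and
\[
R[\psi]=\frac\eps2D(v)P_i''+v\dot\gamma_i-\tfrac d{dt}b(t,\gamma_i(t))-f(v)
+\lambda\dot\theta_i\le\Lambda+\kappa .
\]
If $t\notin B'$, then $t\in A_i$, and with $y=\gamma_i(t)$ we get
$R[\psi]\le\frac\eps2D(v)P_i''+\rho_{t,y}(v)+\kappa$. Outside the core, $P_i''=0$ and
$v=v_i^\pm$, so that $R[\psi]\le2\kappa$ by \eqref{e:fit}. In the core, \eqref{e:fit}
and \eqref{e:profile} give $R[\psi]\le2(\ell_i-f)^+(v)+3\kappa$.

Accordingly, if $t\in A_i$ and $x-\gamma_i(t)$ lies in the core, we set
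\[
e_i(t,x):=\frac{2(\ell_i-f)^+(v)}{\sqrt{\sigma(v)}},\qquad v=P_i'\big(x-\gamma_i(t)\big),
\]
and we set $e_i:=0$ otherwise. Then \eqref{e:super} holds with
\[
e:=\max_ie_i,\qquad k:=3\kappa+2\max|f|\,\one_B+\Lambda\one_{B'},
\]
and $\int_0^Tk\le C\kappa$. By \eqref{e:profile}, $dx=\eps D(v)(2g_i(v))^{-1}dv$ in the
core. Thus for $t\in A_i$
\[
\frac1{2\eps}\int_\R\!dx\,e_i^2
=\int_{v_i^-}^{v_i^+}\!dv\,\frac{[(\ell_i-f)^+]^2}{g_i}\,\frac D\sigma
\le\int_{u_-}^{u_+}\!dv\,\rho^+_{t,\gamma_i(t)}\,\frac D\sigma .
\]
Distinct indices $i$ with $t\in A_i$ correspond to distinct corners. Summing over $i$
and integrating in $t$ completes the proof of \eqref{e:cost}.
\end{proof}

\noindent
\textbf{Proof of Theorem~\ref{t:main}, item (iii): $\Gamma$-limsup inequality.}
We can assume $H(u)<+\infty$. Fix $\kappa\in(0,1)$ and a small $\eps$. Let
$J,\psi,k,e$ be given by Proposition~\ref{p:barrier}, and let
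$\tilde J,\tilde\psi,\tilde k,\tilde e$ be the corresponding objects for the reflected
solution. Choose $a\in C^\infty_{\rm c}((0,1))$ with $0\le a\le\sqrt\sigma$, and
$\sqrt\sigma\le(1+\kappa)a$ on $J\cup\tilde J$. Choose a smooth $\chi:\R\to[0,1]$ equal
to $0$ on $(-\infty,-\kappa]$ and to $1$ on $[\kappa,+\infty)$. Set
\[
E(t,x,z):=(1+\kappa)\Big[\chi\big(z-b(t,x)\big)\,e(t,x)
-\big(1-\chi(z-b(t,x))\big)\,\tilde e(t,-x)\Big]
\]
and consider the Cauchy problem
\begin{equation}
\label{e:beta}
\beta_t+f(\beta_x)=\frac\eps2D(\beta_x)\beta_{xx}-a(\beta_x)\,E(t,x,\beta),
\qquad\beta(0)=b(0).
\end{equation}
The control pushes $\beta$ down when it is above $b+\kappa$, and up when it is below
$b-\kappa$.

\step1 Problem \eqref{e:beta} has a continuous solution with $0\le\beta_x\le1$ and
$\beta_t,\beta_{xx}\in L_{2,\rm loc}([0,T]\times\R)$. To see this, we use the classical
existence theorem \cite[Ch.~V, Theorem~8.1]{LSU}, in the following form. If $A$, $F$ and
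the initial datum are smooth and bounded with all their derivatives, and $\inf A>0$, then
$\beta_t=A(\beta_x)\beta_{xx}+F(t,x,\beta,\beta_x)$ has a smooth solution on
$[0,T]\times\R$, bounded together with $\beta_t$, $\beta_x$, $\beta_{xx}$.

Extend $f$ and $D$ by constants outside $[0,1]$, and $a$ by zero. Mollify $f$, $D$, $b$,
$e$, $\tilde e$, and approximate $b(0)$ locally uniformly by smooth functions, constant
near $\pm\infty$, with slopes in $[0,1]$. Let $\beta^m$ be the corresponding solutions.
Where $\beta^m_x\notin[0,1]$ the control term vanishes, so the maximum principle for the
differentiated equation gives $0\le\beta_x^m\le1$. Moreover $\beta^m_x$ solves
\eqref{e:control}, with the mollified coefficients and with controls bounded in $L_2$.
By \eqref{e:energy}, $\beta^m_{xx}$, and hence $\beta^m_t$, are bounded in
$L_{2,\rm loc}([0,T]\times\R)$. Along a subsequence, therefore, $\beta^m$ converges
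locally uniformly, $\beta^m_x$ converges strongly in $L_{2,\rm loc}$, and
$\beta^m_t,\beta^m_{xx}$ converge weakly. The limit solves \eqref{e:beta}.

\step2 We show that $|\beta-b|\le C\kappa$. Let
$W:=\beta-\psi-2\kappa-\int_0^tk$, so that $W(0)<0$. On $\{W>0\}$ we have
$\beta>b+\kappa$, and so $E(t,x,\beta)=(1+\kappa)e$. By \eqref{e:super},
$R[\psi]\le(1+\kappa)a(\psi_x)e+k$. Subtracting, and using that $f$ and $a$ are Lipschitz
and $e$ is bounded, we find
\[
W_t\le\frac\eps2\big[D(\beta_x)\beta_{xx}-D(\psi_x)\psi_{xx}\big]+C_1|W_x|
\qquad\text{a.e.\ on }\{W>0\}.
\]
Here $C_1$, and $C_2,C_3$ below, may depend on $\eps$ and $\kappa$. Let $\widehat D$ be a
primitive of $D$. By semiconcavity, the distributional $x$-derivative of
$\widehat D(\psi_x)$ is a measure not larger than $D(\psi_x)\psi_{xx}$. We may therefore
replace the square bracket by $[\widehat D(\beta_x)-\widehat D(\psi_x)]_x$. Multiply by
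$W^+\omega$, where $\omega(x):=\exp(-|x|)$, and integrate by parts. There is no
contribution from infinity, since $W_x$ is bounded. We obtain
\begin{align*}
\frac12\frac d{dt}\int_\R\!dx\,(W^+)^2\omega
&\le\int_\R\!dx\,\Big[-\frac\eps2(\min D)\,|(W^+)_x|^2+C_2\,W^+|(W^+)_x|\Big]\omega\\
&\le C_3\int_\R\!dx\,(W^+)^2\omega .
\end{align*}
By Gronwall's inequality $W\le0$, whence $\beta\le b+C\kappa$. The same argument, applied
to $-\beta(t,-x)$ and $\tilde\psi$, gives $\beta\ge b-C\kappa$.

\step3 Set $u^{\eps,\kappa}:=\beta_x\in\mc X$. By Step~2,
$d_{\mc U}(u^{\eps,\kappa},u)\le C\kappa$. Differentiating \eqref{e:beta}, we see that
$u^{\eps,\kappa}$ solves \eqref{e:control} with a control bounded by $|E(t,x,\beta)|$,
because $a\le\sqrt\sigma$. By Lemma~\ref{l:apriori}, \eqref{e:cost} and \eqref{e:sum},
\begin{equation}
\label{e:final}
H_\eps(u^{\eps,\kappa})\le\frac{(1+\kappa)^2}{2\eps}\int\!dt\,dx\,(e^2+\tilde e^2)
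\le(1+\kappa)^2(H^\cup+H^\cap)\le(1+\kappa)^2H(u).
\end{equation}
These bounds hold for each $\kappa$ and all sufficiently small $\eps$. Letting
$\kappa=\kappa(\eps)\to0$ slowly enough, we get $u^\eps\to u$ in $\mc U$ with
$\varlimsup_\eps H_\eps(u^\eps)\le H(u)$. By item (ii), $u^\eps\to u$ in $\mc X$.
\qed

\begin{remark}
\rm The recovery sequence has the same initial datum as $u$. Furthermore, if $f$ is affine
on no interval, item (i) and \eqref{e:final} show that equality holds in \eqref{e:sum}.
The entropy cost of every solution with $H(u)<+\infty$ is thus a sum over its corners, as
was known in \cite{BBMN} for solutions of bounded variation. This is in agreement with the
concentration theorems of \cite{Ma,AMT}.
\end{remark}

\end{document}
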